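\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=2pt}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}

\begin{document}

\title[Soliton resolution for the good Boussinesq equation]{Soliton resolution and blow-up for the good Boussinesq equation}
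\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The travelling waves of the KP-II equation are governed by the good Boussinesq equation, with the transverse variable as time. We study this equation for arbitrary real data in the energy space. A solution which does not blow up in positive time is bounded, and in every cone $|x|\le\beta t$, with $\beta$ less than the speed of sound, it converges in the energy norm to a finite sum of decoupled solitons. We also determine which data blow up. A solution exists for all real times if and only if its third-order Lax operator, shifted by a constant, is a product of three real first-order operators. It exists for all positive times if and only if it is obtained from such a solution by adding finitely many solitons with the B\"acklund transform. No smallness, weighted decay or generic spectral condition is assumed.
\end{abstract}

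\maketitle
\tableofcontents

\section{Introduction}

We study the good Boussinesq equation on the line, written as a system for a pair $U=(u,\omega)$ of real functions of $(t,x)$:
\be\label{gb}
u_t=\omega_x,\qquad \omega_t=\big(4u-\tfrac13u_{xx}-u^2\big)_x,\qquad U_{|t=0}=U_0 .
\ee
We characterize the data of finite energy for which the solution is global, and we prove that every global solution resolves into solitons in the subsonic region.

\subsection{The good Boussinesq equation}

Eliminating $\omega$ and setting $u=4\tilde u(\sqrt{48}\,t,\sqrt{12}\,x)$ gives the usual form $\tilde u_{tt}-\tilde u_{xx}+\tilde u_{xxxx}+(\tilde u^2)_{xx}=0$. The coefficients in \eqref{gb} come from the Kadomtsev--Petviashvili II equation
\be\label{kp}
u_s+u_{xxx}+6uu_x+3\omega_y=0,\qquad \omega_x=u_y,
\ee
where $s$ is the time: $U(y,x-12s)$ solves \eqref{kp} exactly when $U$ solves \eqref{gb}.

\medskip
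\noindent{\it Well-posedness and energy.} The energy space is $X:=H^1(\R)\times L^2(\R)$. We set
$$\|U\|_J^2:=\int_J\big(\omega^2+4u^2+\tfrac13u_x^2\big)dx,\qquad \|U\|:=\|U\|_\R,\qquad E(U):=\|U\|^2-\frac23\int_\R u^3\,dx .$$
The linear flow is unitary on $X$, and the nonlinearity $(0,-(u^2)_x)$ is a bounded quadratic map from $X$ to $X$. Hence every $U_0\in X$ generates a maximal solution $U\in C((T_-,T_+);X)$, and $\|U(t)\|\to\infty$ as $t\to T_+$ if $T_+<\infty$. The solution is unique among distributional solutions in $L^\infty_{\rm loc}X$. It conserves $E$, and on compact time intervals it is a limit of smooth solutions. For rougher data see \cite{Linares,Kishimoto}.

\medskip
\noindent{\it Linear waves and solitons.} Linear waves have the frequencies $\pm\xi(4+\xi^2/3)^{1/2}$, so their group velocity is at least $2$ in modulus. We call $2$ the speed of sound. The nonzero travelling waves in $X$ are the translates of the solitons $\bQ_c(x-ct)$, where
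$$\bQ_c:=(Q_c,-cQ_c),\qquad Q_c(x):=\frac{2h^2}{\cosh^2(hx)},\qquad h^2=3-\frac{3c^2}4,\qquad |c|<2 .$$

\subsection{Large time behavior}

Chen \cite{Chen} recently proved that localized solutions of KP-II scatter, whatever their size. KP-II has no localized solitary waves \cite{BouardSaut}, and its known coherent structures have infinite mass. The line solitons and the resonant Y-shaped solitons \cite{Mizumachi} are travelling waves. Describing all such waves is a question about the global dynamics of \eqref{gb}.

These dynamics include both instability and blow-up. The solitons are orbitally stable for $1<|c|<2$ \cite{BonaSachs} and unstable for $|c|\le1$ \cite{Liu93,LOWX}. Some solutions blow up in finite time, and sufficient conditions for blow-up or for global existence are given by concavity and potential well arguments \cite{KL,Sachs,Liu95}. Explicit solutions show that a slow soliton can split, that two solitons can merge, and that a collision can create a singularity \cite{MOS,BZ}. The asymptotic results for general data that we know concern restricted regimes. Small solutions decay locally in space \cite{MPP}. For power nonlinearities, perturbations of the standing soliton are treated in \cite{Maulen}.

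The equation is integrable \cite{Zakharov}, with a third-order Lax operator which is not self-adjoint \cite{McKean,DTT}. Charlier, Lenells and Wang \cite{CLW} computed the asymptotics for generic solitonless Schwartz data, for the equation without the term $u_{xx}$. Charlier and Lenells \cite{CL} obtained soliton resolution for the ``bad'' Boussinesq equation, for Schwartz data satisfying generic spectral assumptions. As far as we know, three questions have remained open for \eqref{gb}: whether global solutions are bounded, whether they resolve into solitons, and which data are global.

\subsection{The Lax pair and the B\"acklund transform}

Let
$$L=L_U:=\pa_x^3+\big(\tfrac32u-3\big)\pa_x+\tfrac34(u_x+\omega),\qquad P_\lambda(k):=k^3-3k-\lambda .$$
System \eqref{gb} is equivalent to $L_t=[\pa_x^2+u,L]$. It is therefore the compatibility condition of each of the two systems
\begin{align}
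L\psi&=\lambda\psi,& \psi_t&=\psi_{xx}+u\psi,\label{lax}\\
L^*\varphi&=\lambda\varphi,& -\varphi_t&=\varphi_{xx}+u\varphi,\label{laxadj}
\end{align}
where $L^*$ is the formal adjoint. We call their solutions {\it eigenfunctions} and {\it adjoint eigenfunctions}. The parameter $\lambda$ is always real, and no decay is required. The heat operator which is the spectral problem of KP-II in \cite{Chen} is here the time evolution.

Call a real function $v$ {\it admissible} if $v\in L^\infty(\R)$ and $v_x\in H^1(\R)$. Suppose that $L_U\psi=\lambda\psi$, that $\psi>0$, and that $v=\psi_x/\psi$ is admissible. The B\"acklund transform of $U$ is then
\be\label{backlund}
\big(u+2v_x,\ \omega+2(u+v_x+v^2)_x\big)\in X .
\ee
The limits $v(\pm\infty)$ exist and are roots of $P_\lambda$. We say that \eqref{backlund} is obtained from $U$ by {\it adding a soliton} if $v(-\infty)<v(+\infty)$. For example, $U=0$ and $\psi=e^{ax}+e^{bx}$, with two roots $a<b$, give $\bQ_{-a-b}$. Finally, we call $U\in X$ {\it disconjugate} if there are $\lambda\in\R$ and admissible $v_1,v_2,v_3$ such that
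\be\label{polya}
L_U-\lambda=(\pa_x-v_3)(\pa_x-v_2)(\pa_x-v_1).
\ee
The name refers to P\'olya's theorem \cite{Polya}: the solutions of $L\psi=\lambda\psi$ then have at most two zeros.

\subsection{Statement of the results}

\begin{theorem}[Soliton resolution]\label{thmres}
Let $U\in C([0,\infty);X)$ solve \eqref{gb}. Then $\sup_{t\ge0}\|U(t)\|<\infty$. For every $\beta\in(0,2)$ there exist an integer $m\ge0$, speeds $c_1,\dots,c_m\in(-2,2)$ and $C^1$ functions $x_1,\dots,x_m$ such that, as $t\to+\infty$,
$$\dot x_j(t)\to c_j,\qquad x_{j+1}(t)-x_j(t)\to+\infty,$$
and
\be\label{resolution}
\Big\|U(t)-\sum_{j=1}^m\bQ_{c_j}(\cdot-x_j(t))\Big\|_{[-\beta t,\beta t]}\longrightarrow0 .
\ee
\end{theorem}

\begin{theorem}[Global existence versus blow-up]\label{thmcrit}
Let $U_0\in X$.
\begin{enumerate}
\item The solution exists for all $t\in\R$ if and only if $U_0$ is disconjugate.
\item The solution exists for all $t\ge0$ if and only if $U_0$ is obtained from a disconjugate datum by adding finitely many solitons, possibly none.
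\end{enumerate}
\end{theorem}

Applying both theorems in the two time directions gives the following statement.

\begin{corollary}[Travelling waves of KP-II]
The solutions $U(y,x-12s)$ of \eqref{kp} with $U\in C(\R;X)$ correspond bijectively, through their traces on $\{s=y=0\}$, to the disconjugate data. As $y\to\pm\infty$, each of them resolves into finitely many line solitons in every sector $|x-12s|\le\beta|y|$ with $\beta<2$, in the sense of \eqref{resolution}.
\end{corollary}

\subsection{Comments on the results}

\noindent 1. {\it Scope of the resolution.} Theorem \ref{thmres} holds for every global solution and along all times. It covers the unstable solitons and the borderline speeds $c=\pm1$. It allows equal speeds, and it allows $m$ to grow as $\beta\to2$.

\medskip
\noindent 2. {\it What is not proved.} The cones in \eqref{resolution} exhaust the speeds of the solitons and avoid those of the linear waves. The theorem says that all the energy not carried by solitons escapes at least at the speed of sound. We do not prove that this part of the solution disperses. This is the same type of statement as in the energy space theory of KdV solitons \cite{MartelMerle}.

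\medskip
\noindent 3. {\it The criterion.} Theorem \ref{thmcrit} involves only ordinary differential equations at the initial time. That a factorization gives global existence is the usual benefit of a Miura map, here that of Fordy and Gibbons \cite{FG}. The new point is necessity. The proof also shows that $CE(U_0)$ additions suffice in (ii), for an absolute constant $C$. It yields a simple test as well: the solution blows up in positive time as soon as $U_0$ has no Jost function, in the sense of Section \ref{secjost}, for some $k>2$ (Proposition \ref{propcont}).

\subsection{Strategy of the proof}

We do not solve an inverse scattering problem. The main tool is the maximum principle for the heat equations in \eqref{lax} and \eqref{laxadj}.

\step1 {\it Global solutions are bounded} (Section \ref{secbound}). We use Levine's concavity method \cite{Levine}, in test function form, as Cazenave \cite{Cazenave} used concavity for the Klein--Gordon equation. The natural functional $\|\pa_x^{-1}u\|_{L^2}^2$ is infinite in general, so the low frequencies must be treated separately.

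\step2 {\it Positive adjoint eigenfunctions} (Sections \ref{secjost} and \ref{secremove}). For a bounded solution and large $\lambda$, there is an adjoint eigenfunction which is positive for all $t\ge0$. We decrease $\lambda$. The maximum principle prevents the appearance of a zero, so the continuation stops only at a positive bound state. The inverse B\"acklund transform then removes a soliton and lowers the energy by a definite amount. After finitely many removals no large soliton is left. This gives Theorem \ref{thmcrit} (Section \ref{seccrit}).

\step3 {\it Decay without solitons} (Section \ref{secdecay}). In the Miura variables, the momentum virial has no cubic term when it is written in the right moving frame. It gives decay in the cone for large solutions. The passage to the energy norm uses equicontinuity, obtained from conservation laws as in \cite{KV}.

\step4 {\it Putting the solitons back} (Section \ref{secres}). We write $u=u^0+2\sigma_{xx}$, where $u^0$ decays in the cone. Every local limit of $\sigma$ is convex in $(t,x)$. A monotonicity argument along the level curves of $\sigma_x$ then excludes collisions, splittings and mergers at late times.

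\medskip
Miura and B\"acklund maps have been used for stability problems near one soliton in \cite{MV,MT,Pompili}. The positivity of Wronskians of solutions of heat equations, used in Step 4, belongs to the circle of ideas of \cite{KM,OW}.

\medskip
\noindent{\bf Notations.} We write $f\lesssim g$ if $f\le Cg$; a subscript indicates a dependence of $C$. The set of real roots of $P_\lambda$ is $Z_\lambda$. For $|\lambda|\le2$ the roots are $k_-(\lambda)\le k_0(\lambda)\le k_+(\lambda)$, with $k_-\le-1\le k_0\le1\le k_+$, and $k_0$ is strictly decreasing. Time reversal $(u,-\omega)(-t,x)$ preserves \eqref{gb} and turns $L$ into $-L^*$. Reflection $(u,-\omega)(t,-x)$ preserves \eqref{gb} and turns $L$ into $-L$.

If a solution $U$ is bounded in $X$, then $u$ is bounded and uniformly continuous in $(t,x)$. Every sequence of translates $U(t_n+\cdot,x_n+\cdot)$ then has a subsequence which converges weakly in $X$ at each time, with $u$ converging locally uniformly. The limit is a solution, which we call a {\it local limit}.

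\section{Eigenfunctions and B\"acklund pairs}

\subsection{Eigenfunctions}

Write $n_\psi(t,x):=\|\psi(t)\|_{H^3(x-1,x+1)}$.

\begin{lemma}[Eigenfunctions]\label{lemeig}
Let $U$ be a solution on an interval containing $t_0$, with $\|U(t)\|+|\lambda|\le K$. Every solution of $L_{U(t_0)}\psi=\lambda\psi$ is the value at $t_0$ of a unique eigenfunction, and with $C=C(K)$,
\be\label{growth}
n_\psi(t,x)\le C\|\psi(t)\|_{L^1(x-1,x+1)},\qquad n_\psi(t',x')\le Ce^{C(|t-t'|+|x-x'|)}n_\psi(t,x).
\ee
The same holds for adjoint eigenfunctions.
\end{lemma}

\begin{proof}
On $J=(x-1,x+1)$, the equation $L\psi=\lambda\psi$ gives $\|\psi_{xxx}\|_{L^2(J)}\lesssim\|\psi\|_{W^{1,\infty}(J)}$. Interpolation gives the first bound. Gronwall's lemma for this ordinary differential equation gives the second bound when $t'=t$. The heat equation gives $\|\psi_t\|_{L^2(J)}\lesssim n_\psi\lesssim\|\psi\|_{L^2(J)}$, hence the second bound when $x'=x$, and uniqueness. For smooth $U$, existence follows from the Lax equation and Frobenius' theorem. In general we approximate $U$ by smooth solutions and pass to the limit using \eqref{growth}. The adjoint case follows by time reversal.
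\end{proof}

We use two facts about the heat equation. First, let $f$ grow at most exponentially and solve $f_t=f_{xx}+af$ with $|a|\le K$. If $f(t)\ge0$, the comparison principle gives
\be\label{comparison}
f(t+s)\ge e^{-Ks}e^{s\pa_x^2}f(t),\qquad s>0 .
\ee
Second, by Widder's theorem \cite{Widder,KT}, every nonnegative solution of $f_t=\Delta f$ for $x\in\R^d$ and $-\infty<t<T$ has the form
\be\label{widder}
f(t,x)=\int_{\R^d}e^{k\cdot x+|k|^2t}\,d\mu(k),\qquad \mu\ge0 .
\ee

\subsection{B\"acklund pairs}

A positive function $\psi$ solves $L\psi=\lambda\psi$ if and only if $v=\psi_x/\psi$ solves the Riccati equation $(R_-)$ below. A positive $\varphi$ solves $L^*\varphi=\lambda\varphi$ if and only if $v=-\varphi_x/\varphi$ solves $(R_+)$:
\be\tag{$R_\pm$}
v_{xx}\mp3vv_x+P_\lambda(v)+\tfrac32uv+\tfrac34(\omega\mp u_x)=0 .
\ee
If $v$ is an admissible solution, then $P_\lambda(v)\in L^2$, so $v(\pm\infty)$ exist and belong to $Z_\lambda$.

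Given an admissible $v$ and $(p,r)\in X$, put
\be\label{pair}
U_\pm=(u_\pm,\omega_\pm):=\big(p\pm v_x,\ r\pm(p+v^2)_x\big).
\ee
For fixed $v$, each of $U_\pm$ determines the other. By substitution, $(R_-)$ for $U_-$ and $(R_+)$ for $U_+$ are both equivalent to
\be\label{defr}
r=-\tfrac43P_\lambda(v)-\tfrac13v_{xx}-2pv .
\ee
In this case we call $(U_-,U_+)$ a {\it B\"acklund pair}; $U_+$ is the transform \eqref{backlund} of $U_-$.

\begin{lemma}[B\"acklund identities]\label{lemback}
Let $(U_-,U_+)$ be a B\"acklund pair.
\begin{enumerate}
\item With $R:=\pa_x^2+v\pa_x+\frac12v_x+v^2+\frac32p-3$,
$$L_{U_-}-\lambda=R\,(\pa_x-v),\qquad L_{U_+}-\lambda=(\pa_x-v)\,R .$$
\item If $a:=v(-\infty)<b:=v(+\infty)$, then $E(U_+)-E(U_-)\ge\frac4{45}(b-a)^5$.
\item Suppose that the pair depends on $t$, with locally bounded norms and fixed $\lambda$, and that
\be\label{burgers}
v_t=(p+v^2)_x .
\ee
Then $U_-$ solves \eqref{gb} if and only if $U_+$ does.
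\item If both solve \eqref{gb} in (iii), then for $k\in\R$, $w:=v-k$ and $\pi:=pw+2kw^2+\frac23w^3$,
\be\label{law}
(\pa_t-2k\pa_x)\pi=\pa_x\Big(\tfrac12(p^2+w_x^2)+2(1-k^2)w^2-\tfrac16(w^2)_{xx}\Big).
\ee
In particular $\int\pi\,dx$ is conserved if $w\in L^\infty_{\rm loc}H^2$.
\end{enumerate}
\end{lemma}

Equation \eqref{burgers} holds if $v=\psi_x/\psi$ for an eigenfunction $\psi$ of $U_-$, or if $v=-\varphi_x/\varphi$ for an adjoint eigenfunction $\varphi$ of $U_+$. The two cases correspond through $\varphi=1/\psi$. By Darboux's lemma, $\pa_x-v$ then intertwines the operators $\pa_t-\pa_x^2-u_-$ and $\pa_t-\pa_x^2-u_+$.

\begin{proof}
Part (i) follows by expanding the products and using \eqref{defr}. For (ii), write $P=P_\lambda$. The difference of the energy densities of $U_+$ and $U_-$ is
\begin{multline*}
4r(p_x+2vv_x)+16pv_x+\tfrac43p_xv_{xx}-4p^2v_x-\tfrac43v_x^3\\
=-\pa_x\big(\tfrac43vv_x^2+4p^2v+\tfrac{16}3pP(v)\big)-\tfrac{32}3vP(v)v_x .
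\end{multline*}
Since $P(s)=(s-a)(s-b)(s+a+b)$, integration gives, with $h=\frac{b-a}2$,
$$E(U_+)-E(U_-)=-\frac{32}3\int_a^bsP(s)\,ds=\frac{128}3h^3\Big(\frac{(a+b)^2}4+\frac{h^2}{15}\Big).$$

For (iii), \eqref{burgers} shows that the first equation of \eqref{gb} is $p_t=r_x$ for both signs. If it holds, then $v_{tt}=\pa_x(r_x+2vv_t)=\pa_x(4v_x-\frac13v_{xxx}-2pv_x)$. This is half the difference of the second equations of \eqref{gb} for $U_+$ and $U_-$.

For (iv), let $D=\pa_t-2k\pa_x$. From \eqref{burgers} and $p_t=r_x$,
$$Dw=(p+w^2)_x,\qquad D(p+4kw)=\big(4(1-k^2)w-\tfrac13w_{xx}-2pw-\tfrac43w^3\big)_x .$$
Inserting these in $D\pi=wD(p+4kw)+(p+2w^2)Dw$ gives \eqref{law}. All products are legitimate, since locally $w\in H^2$, $w_t\in L^2$, $p\in H^1$ and $p_t\in H^{-1}$.
\end{proof}

\section{Global solutions are bounded}\label{secbound}

\begin{proposition}[Uniform bound]\label{propbound}
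If $U$ is a solution on $[0,\infty)$, then $E\ge0$ and $\sup_{t\ge0}\|U(t)\|<\infty$.
\end{proposition}

\begin{proof}
Write $N(t):=\|U(t)\|^2$ and $N_1(f):=\int(4f^2+\frac13f_x^2)$, so that $2\int u^3=3N-3E$. Let $\Pi_\kappa$ be the Fourier projection on $|\xi|\le\kappa$. Fix $t_0\ge0$ with $N(t_0)\le K$.

\step1 A test function estimate. Suppose that $I(t)=\|\phi(t)\|_{L^2}^2$ satisfies
\be\label{concave}
I''\ge\tfrac92\|\phi_t\|_{L^2}^2+\tfrac12N-A\qquad\mbox{on }[t_0,t_0+T].
\ee
Let $\chi:=(1-\frac{t-t_0}T)^{10}$, so that $\chi'^2=\frac{10}9\chi\chi''$. Integrating by parts over this interval,
$$\int\chi''I=\frac{10}TI(t_0)-\int\chi'I'\le\frac{10}TI(t_0)+\frac12\int\chi''I+\frac{20}9\int\chi\|\phi_t\|_{L^2}^2 .$$
Moreover $\int\chi I''\le|I'(t_0)|+\int\chi''I$. Since $\frac{40}9<\frac92$, we obtain
\be\label{tested}
\int_{t_0}^{t_0+T}\chi N\,dt\le\frac2{11}AT+2|I'(t_0)|+\frac{40}TI(t_0).
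\ee

\step2 Linear growth of $\int N$. Let $\bar u:=\Pi_\kappa u(t_0)$, with $\kappa$ so small, depending on $K$, that $\|\bar u\|_{L^\infty}\le\frac12$. Set $\phi(t):=\pa_x^{-1}(u(t_0)-\bar u)+\int_{t_0}^t\omega$. Then $\phi_t=\omega$ and $\phi_x=u-\bar u$, so
$$I''=5\|\omega\|_{L^2}^2+N_1(u)-3E+2\int\big(4\bar uu+\tfrac13\bar u_xu_x-\bar uu^2\big).$$
The last term is at most $\frac12N_1(u)+4N_1(\bar u)$ in modulus. Thus \eqref{concave} holds for every $T$ with $A=3E+4N_1(\bar u)$. Letting $T\to\infty$ in \eqref{tested} gives $A\ge0$, and letting $\kappa\to0$ gives $E\ge0$. For a fixed $\kappa$, \eqref{tested} gives
\be\label{lineargrowth}
\int_{t_0}^{t_0+T}N\,dt\lesssim_K1+T,\qquad T>0 .
\ee

\step3 Return to a fixed ball. Now take $T\ge1$, $\kappa=T^{-2/3}$ and $\phi:=\pa_x^{-1}(1-\Pi_\kappa)u$. We have
$$\Big|\frac d{dt}\|\Pi_\kappa U\|^2\Big|=2\Big|\int u^2\,\pa_x\Pi_\kappa\omega\Big|\lesssim\kappa^{3/2}\|\Pi_\kappa U\|\,N .$$
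By \eqref{lineargrowth}, $\|\Pi_\kappa U\|\lesssim_K1$ on $[t_0,t_0+T]$. Hence $\|\Pi_\kappa u\|_{L^\infty}\le1$ there, if $T$ is large in terms of $K$. Since
$$I''=2\|\phi_t\|_{L^2}^2-2N_1\big((1-\Pi_\kappa)u\big)+3N-3E-2\int u^2\,\Pi_\kappa u,$$
\eqref{concave} holds with $A=3E$. Also $I(t_0)\le KT^{4/3}$ and $|I'(t_0)|\le2KT^{2/3}$. By \eqref{tested}, for some $T=T(K)$ there is $t_1\in[t_0+\frac T4,t_0+\frac T2]$ with $N(t_1)\le2^{12}(E+1)$.

\step4 Conclusion. Take $K:=\max(N(0),2^{12}(E+1))$ and iterate Step 3. By \eqref{lineargrowth}, $\int_t^{t+1}N$ is bounded for $t\ge0$. Since $|\frac d{dt}\|u\|_{L^2}^2|=2|\int u_x\omega|\lesssim N$, the norm $\|u(t)\|_{L^2}$ is bounded. Finally $N\le E+C\|u\|_{L^2}^{5/2}N^{1/4}$.
\end{proof}

\section{Jost functions}\label{secjost}

Let $|k|>1$ and $\lambda=k^3-3k$. A {\it Jost function} of $U$ is a function $w\in H^2(\R)$ such that $v=k+w$ solves $(R_+)$. This equation reads
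\be\label{jost}
M_kw=-f_k-\big(\tfrac32uw-3ww_x+3kw^2+w^3\big),
\ee
where $M_k:=\pa_x^2-3k\pa_x+3k^2-3$ and $f_k:=\frac32ku+\frac34(\omega-u_x)$.

\begin{lemma}[Jost functions]\label{lemjost}
\begin{enumerate}
\item There is at most one Jost function $w_k[U]$. If $\|U\|+\|w_k[U]\|_{H^2}\le K$, then $w_{k'}[U']$ exists and is Lipschitz in $(k',U')$ near $(k,U)$. The size of the neighborhood and the Lipschitz constant depend only on $k$ and $K$.
\item Let $U$ be a solution on an interval, on which $w_k[U(t)]$ exists. Then $k+w_k=-\varphi_x/\varphi$ for a positive adjoint eigenfunction $\varphi$.
\item If $\|U\|\le K$ and $|k|$ is large in terms of $K$, then $w=w_k[U]$ exists, $\|w\|_{H^2}\lesssim_{k,K}1$, and with $w_1:=-M_k^{-1}f_k$,
\be\label{largek}
|k|\,\|w\|_{H^1}+k^2\Big\|w+\frac u{2k}\Big\|_{L^2}+k^4\|w-w_1\|_{L^2}\lesssim_K1 .
\ee
\end{enumerate}
\end{lemma}

\begin{proof}
By reflection we may assume $k>1$.

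\step1 Proof of (i). Both characteristic roots of $M_k$ have positive real part. The linearization of \eqref{jost} is $M_k+a\pa_x+b$, with $\|a\|_{L^2}+\|b\|_{L^2}\lesssim_{k,K}1$. By Gronwall's lemma, its propagator from $x$ to $x'\le x$ is bounded by
\be\label{propagator}
Ce^{-2c(x-x')+C\sqrt{x-x'}}\lesssim_{k,K}e^{-c(x-x')},\qquad c>0 .
\ee
Hence this operator is invertible from $H^2$ to $L^2$, with a uniformly bounded inverse. The difference of two Jost functions solves a homogeneous equation of the same form, which gives uniqueness. Since \eqref{jost} is polynomial in $(k,w,U)$, the implicit function theorem applies with uniform constants.

\step2 Proof of (ii). Let $\varphi^t(x):=\exp(-\int_0^x(k+w_k[U(t)]))$, and let $\varphi$ be the adjoint eigenfunction equal to $\varphi^{t_0}$ at some time $t_0$. Fix $t$ and put $h:=\varphi(t)/\varphi^t$. By \eqref{growth}, $h_x$ and $h_{xx}$ are $O(e^{C\sqrt{|x|}})$. Since $\varphi^t(1+\eps h)$ solves $L^*\varphi=\lambda\varphi$ for all $\eps$, the function $h_x$ solves the linearization of \eqref{jost}. By \eqref{propagator}, $h_x=0$. So $h$ depends only on $t$. It is continuous and does not vanish, hence it is positive.

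\step3 Proof of (iii). The symbol of $M_k$ has modulus comparable to $k^2+\xi^2$. This gives $\|w_1\|_{H^1}\lesssim k^{-1}$ and $\|w_1+\frac u{2k}\|_{L^2}\lesssim k^{-2}$. Also $M_k^{-1}$ has norm $O(k^{-1})$ from $L^2$ to $H^1$, and $O(k^{-2})$ on $L^2$. On a ball $\|w\|_{H^1}\le C/k$, the bracket in \eqref{jost} has size $O(k^{-1})$ in $L^2$ and a bounded Lipschitz constant. The contraction principle gives a solution with $\|w-w_1\|_{L^2}\lesssim k^{-3}$, and \eqref{jost} gives the $H^2$ bound. Now $\frac32uw+3kw^2=3kw(w+\frac u{2k})$, so the bracket is in fact $O(k^{-2})$ in $L^2$. This proves \eqref{largek}.
\end{proof}

\begin{proposition}[High frequencies]\label{prophigh}
Let $U$ be a solution on $[0,\infty)$.
\begin{enumerate}
\item The orbit is equicontinuous: $\sup_{t\ge0}\|U(t,\cdot+h)-U(t)\|\to0$ as $h\to0$.
\item Let $\chi\in C_c^\infty(\R)$, $\chi_t:=\chi(\cdot/t)$ and $g(t):=\|\chi_tU(t)\|^2-\frac23\int\chi_t^2u^3$. Then
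$$\lim_{\eta\to0}\ \limsup_{t\to\infty}\ \sup_{t\le t'\le(1+\eta)t}|g(t')-g(t)|=0 .$$
\end{enumerate}
\end{proposition}

By (i), the convergence to a local limit is strong in the energy norm on bounded intervals, at each time.

\begin{proof}
The solution is bounded by Proposition \ref{propbound}. For large $|k|$, let $\pi_k$ be the density of Lemma \ref{lemback} (iv) for $U_+=U$ and $w=w_k[U]$. Here $p=u-w_x$, so \eqref{largek} gives
$$\pi_k=uw_1+2kw_1^2-\frac{u^3}{12k^3}-\frac12(w^2)_x+O_{L^1}(k^{-4}).$$
Put $e(\xi):=|\hat\omega|^2+(4+\frac13\xi^2)|\hat u|^2$. By Plancherel's theorem,
$$\int(uw_1+2kw_1^2)\,dx=\int\frac{\frac98k\,e(\xi)+\frac34(3k^2+3+\xi^2)\Re(\hat u\overline{\hat\omega})}{9(k^2-1)^2+(3k^2+6)\xi^2+\xi^4}\,d\xi .$$
The term containing $\hat u\overline{\hat\omega}$ is even in $k$. Define
$$\cH_k(U):=\int\frac{(3k^2+6)\xi^2+\xi^4}{9(k^2-1)^2+(3k^2+6)\xi^2+\xi^4}\,e(\xi)\,d\xi .$$
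The multiplier is comparable to $\min(1,\xi^2/k^2)$. So a bounded subset of $X$ is equicontinuous if and only if $\cH_k\to0$ uniformly on it as $k\to\infty$. The formulas above give
$$4k^3\int(\pi_k-\pi_{-k})\,dx=E(U)-\cH_k(U)+O(k^{-1}).$$
The left-hand side and $E$ are conserved. Hence $\cH_k(U(t))=\cH_k(U_0)+O(k^{-1})$ uniformly in $t$, which proves (i).

Commuting $\chi_t$ with $M_k^{-1}$ and $\pa_x$ costs $O_k(1/t)$. The same computation therefore gives, for $t\ge1$,
$$G_k(t):=4k^3\int\chi_t^2(\pi_k-\pi_{-k})\,dx=g(t)-\cH_k(\chi_tU(t))+O(k^{-1})+O_k(t^{-1}).$$
By (i), the family $\chi_tU(t)$ is equicontinuous. By \eqref{law}, $|G_k'(t)|\lesssim_k1/t$. Letting $t\to\infty$, then $\eta\to0$, then $k\to\infty$ proves (ii).
\end{proof}

\section{Removing the solitons}\label{secremove}

\subsection{Positive adjoint eigenfunctions}

\begin{lemma}[The Riccati equation near a root]\label{lemroot}
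For each $\lambda$ there is $\eps_0>0$, less than half the distance between distinct roots, with the following property. Let $v$ solve $(R_+)$ or $(R_-)$ on a bounded interval $J$, with $|v-k|\le\eps_0$ on $J$ for some $k\in Z_\lambda$. Then
$$\|v_x\|_{H^1(J)}\lesssim_\lambda\|U\|_J+\max_{\pa J}\big(|v-k|+|v_x|\big).$$
\end{lemma}

\begin{proof}
The equation is $v_{xx}\mp3vv_x+P_\lambda(v)=f$, with $\|f\|_{L^2(J)}\lesssim\|U\|_J$. If $k\neq0$, multiply by $v_x$. The terms $v_xv_{xx}$ and $P_\lambda(v)v_x$ are derivatives, and $v$ stays away from zero, so we get the bound on $\|v_x\|_{L^2(J)}$. If $k=0$, then $\lambda=0$. Multiplying by $v$ then bounds $\int_J(v_x^2+3v^2-v^4)$, with the same conclusion. Finally multiply by $v_{xx}$, and integrate $P_\lambda(v)v_{xx}$ by parts.
\end{proof}

\begin{lemma}[Eigenfunctions which stay positive]\label{lempos}
Let $U$ be a solution on $[0,\infty)$. Let $\varphi$ be an adjoint eigenfunction which is positive for all $t\ge0$, and let $v:=-\varphi_x/\varphi$.
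\begin{enumerate}
\item $|v|+|v_x|\le C$, where $C$ depends only on bounds for $\|U\|$ and $|\lambda|$.
\item Let $v_n$ be such functions, with parameters $\lambda_n\to\lambda$, and suppose that $U(t_n,x_n+\cdot)$ tends weakly to zero. Then
$$\limsup_{n\to\infty}\big(\pa_xv_n+\dist(v_n,Z_\lambda)^2\big)(t_n,x_n)\le0 .$$
\item $\sup_{t\ge0}\big(\|v_x\|_{H^1}+\|P_\lambda(v)\|_{L^2}\big)<\infty$, and $v(t,\pm\infty)$ do not depend on $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step1 Proof of (i). By \eqref{growth} and the time reversed form of \eqref{comparison},
$$n_\varphi(t,x)\lesssim n_\varphi(t+1,x)\lesssim\|\varphi(t+1)\|_{L^1(x-1,x+1)}\lesssim\varphi(t,x).$$

\step2 Proof of (ii). Translate by $(t_n,x_n)$, normalize the eigenfunctions to be $1$ at the origin, and extract a subsequence. The local limit of $U$ has zero data, so it vanishes. The eigenfunctions converge locally uniformly, with two derivatives in $x$, to a positive solution of $-\varphi_t=\varphi_{xx}$ and $P_\lambda(-\pa_x)\varphi=0$ on $t\ge0$. By \eqref{widder}, the limit is $\sum_{k\in Z_\lambda}a_ke^{-kx-k^2t}$ with $a_k\ge0$. For this function, $v$ is the mean and $-v_x$ is the variance of a probability measure on $Z_\lambda$. The variance is at least $\dist(v,Z_\lambda)^2$.

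\step3 Proof of (iii). By (ii), there are $R,\delta>0$ such that
\be\label{down}
\|U(t)\|_{[x-R,x+R]}\le\delta\quad\Longrightarrow\quad v_x\le-\dist(v,Z_\lambda)^2+\tfrac12\eps_0^2\ \mbox{ at }(t,x).
\ee
Fix $t$. The points where the hypothesis fails are covered by a bounded number of intervals of length $4R$. On each remaining interval, \eqref{down} shows that $v$ crosses each component of $\{\dist(\cdot,Z_\lambda)\ge\eps_0\}$ at most once, downwards and with speed at least $\frac12\eps_0^2$. So $\R$ is the union of a set of bounded measure and of a bounded number of intervals on which Lemma \ref{lemroot} applies. All these bounds are uniform in $t$. Together with (i) and $(R_+)$, this bounds $\|v_x\|_{H^1}$ and then $\|P_\lambda(v)\|_{L^2}$. By \eqref{burgers}, $v_t\in L^\infty L^2$, so the limits at $\pm\infty$ are constant in time.
\end{proof}

\subsection{Continuation in the spectral parameter}

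For a solution $U$ on $[0,\infty)$, let $\cK(U)$ be the set of $k$ with $|k|>1$ such that $w_k[U(t)]$ exists for all $t\ge0$ and is bounded in $H^2$. By Proposition \ref{propbound} and Lemma \ref{lemjost}, this set is open and contains all large $|k|$. Moreover $k\mapsto w_k\in L^\infty([0,\infty);H^2)$ is continuous on it.

\begin{proposition}[The first obstruction is a bound state]\label{propcont}
Let $k_*:=\inf\{k\ge1:(k,\infty)\subset\cK(U)\}$ and $\lambda_*:=k_*^3-3k_*$. There is an adjoint eigenfunction with parameter $\lambda_*$, positive for all $t\ge0$, such that $v(+\infty)=k_*$. If $k_*>1$, then $v(-\infty)<k_*$. In particular $k_*\le2$.
\end{proposition}

\begin{proof}
\step1 The limit. For $k>k_*$ let $\varphi_k$ be the eigenfunction of Lemma \ref{lemjost} (ii), with $\varphi_k(0,0)=1$, and let $v_k=k+w_k$. By Lemma \ref{lempos} (i), the derivatives of $\log\varphi_k$ in $t$ and $x$ are bounded uniformly as $k\downarrow k_*$. A subsequence converges to a positive adjoint eigenfunction. Let $v$ be its Riccati function; Lemma \ref{lempos} (iii) applies to it.

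The largest root of $P_{\lambda_*}$ is $k_*$. Suppose that $v(+\infty)<k_*$, and choose $\ell\notin Z_{\lambda_*}$ between these two numbers. Since $v_k(0,+\infty)=k>\ell$, there are points $x_k\to\infty$ at which $v_k(0,x_k)=\ell$ and $\pa_xv_k(0,x_k)\ge0$. This contradicts Lemma \ref{lempos} (ii). Hence $v(+\infty)=k_*$.

\step2 The other end. Suppose that $k_*>1$ and $v(-\infty)=k_*$. The root $k_*$ is simple, so $w:=v-k_*\in H^2$ at each time. By \eqref{burgers}, $w\in L^\infty_{\rm loc}H^2$. Lemma \ref{lemback} (iv) shows that
$$\int\pi\,dx=\int\Big(uw+\frac23(2k_*+v)w^2\Big)dx$$
is conserved. The roots of $P_{\lambda_*}$ add up to zero, so every real root $k'$ satisfies $2k_*+k'>0$. Since $P_{\lambda_*}(v)$ is bounded in $L^2$, we have $2k_*+v\ge c>0$ outside a set whose measure is bounded uniformly in $t$. Hence $\|w\|_{L^2}^2\lesssim1+\|w\|_{L^2}$, and $w$ is bounded in $H^2$. Thus $k_*\in\cK(U)$, which contradicts the openness of this set.

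So if $k_*>1$, the polynomial $P_{\lambda_*}$ has a second real root. This forces $\lambda_*\le2$, that is, $k_*\le2$.
\end{proof}

\begin{proposition}[Finitely many removals]\label{propchain}
Let $U$ be a solution on $[0,\infty)$ and $\eps>0$. There are solutions $U^0,\dots,U^n=U$ on $[0,\infty)$, with $n\le12\eps^{-5}E(U)$, such that:
\begin{enumerate}
\item each $U^j$ is obtained from $U^{j-1}$ by adding a soliton, with $v^j=\psi^j_x/\psi^j$ for a positive eigenfunction $\psi^j$ of $U^{j-1}$, whose parameter satisfies $|\lambda_j|\le2$;
\item $v^j$ and $v^j_x$ are bounded on $[0,\infty)\times\R$;
\item $\cK(U^0)\supset\{|k|>1+\eps\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\cK(U)$ does not contain $\{|k|>1+\eps\}$. After a reflection we may assume $k_*>1+\eps$. Take $v$ from Proposition \ref{propcont}; then $v(+\infty)-v(-\infty)>\eps$, because the other roots are less than $1$. Form the B\"acklund pair with $U_+=U$. By Lemmas \ref{lempos} and \ref{lemback}, $U_-$ is a solution on $[0,\infty)$ and $E(U_-)\le E(U)-\frac4{45}\eps^5$. We repeat the argument with $U_-$. The energies are nonnegative by Proposition \ref{propbound}, so the process stops after at most $12\eps^{-5}E(U)$ steps.
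\end{proof}

\begin{lemma}[The middle eigenfunction]\label{lemmiddle}
Let $\cK(U)\supset\{|k|>1+\eps\}$, and let $|\lambda|<2$ be such that $|k_\pm(\lambda)|>1+\eps$. Then $U$ has a positive eigenfunction $\psi$ with parameter $\lambda$ such that $\psi_x/\psi-k_0(\lambda)\in L^\infty([0,\infty);H^2)$.
\end{lemma}

\begin{proof}
\step1 Ordering. For $k>1+\eps$ and $k'<-1-\eps$, let $\delta:=v_k-v_{k'}$. We claim that $\inf\delta>0$ on $[0,\infty)\times\R$. This is true for large $k$ and $-k'$ by \eqref{largek}, and it is an open condition on $(k,k')$. By connectedness, it suffices to show that $\delta\ge0$ implies $\inf\delta>0$.

By Darboux's lemma, $\delta\varphi_{k'}=(\pa_x+v_k)\varphi_{k'}$ solves the backward heat equation with the bounded potential $u-2\pa_xv_k$. The derivatives of $\log\varphi_{k'}$ are bounded. So \eqref{comparison} gives, for every $R\ge1$,
$$\delta(t,x)\ge c_R\int_{x-R}^{x+R}\delta(t+1,x')\,dx'\ge c_R\big(2R(k-k')-C\sqrt R\big),$$
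with $c_R>0$ and $C$ independent of $R$. A large $R$ proves the claim.

\step2 The Wronskian. Take $k=k_+(\lambda)$ and $k'=k_-(\lambda)$, and write $\varphi_\pm$ for the two adjoint eigenfunctions. Let $W:=\varphi_+\pa_x\varphi_--\varphi_-\pa_x\varphi_+=\delta\varphi_+\varphi_->0$. Differentiating and using \eqref{laxadj} gives $LW=\lambda W$ and $W_t=W_{xx}+(u-6)W$. So $\psi:=e^{6t}W$ is an eigenfunction, and
$$\psi_x/\psi-k_0=\delta_x/\delta-w_k-w_{k'}$$
is bounded in $H^1$. By $(R_-)$ it is bounded in $H^2$.
\end{proof}

\section{Proof of Theorem \ref{thmcrit}}\label{seccrit}

\begin{lemma}[B\"acklund transforms persist forward]\label{lemforward}
Let $U$ be a solution on $[0,T)$, and let $\bar v$ be an admissible solution of $(R_-)$ for $U(0)$. The eigenfunction $\psi$ with $\psi(0)=\exp\int_0^x\bar v$ is positive on $[0,T)\times\R$, and $v=\psi_x/\psi$ satisfies $v-\bar v\in C([0,T);H^2)$. Consequently the B\"acklund transform of $U$ is a solution on $[0,T)$.
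\end{lemma}

\begin{proof}
On a compact time interval, \eqref{comparison} and \eqref{growth} give $\psi(t,x)\gtrsim\psi(0,x)\gtrsim n_\psi(t,x)$. So $v$ and $v_x$ are bounded. By \eqref{burgers}, $d:=v-\bar v$ is a bounded solution of
$$d_t-d_{xx}-\big((v+\bar v)d\big)_x=\bar v_{xx}+2\bar v\bar v_x+u_x,\qquad d(0)=0 .$$
This linear equation has bounded coefficients and a right-hand side in $L^\infty L^2$. Hence $d\in C_tH^1$. Subtracting the equations $(R_-)$ at times $t$ and $0$ gives $d_{xx}\in C_tL^2$. We conclude with Lemma \ref{lemback} (iii).
\end{proof}

\begin{lemma}[A sufficient condition for disconjugacy]\label{lemfactor}
Let $\psi,\varphi>0$ satisfy $L\psi=\lambda\psi$ and $L^*\varphi=\lambda\varphi$, with $v_1:=\psi_x/\psi$ and $v_3:=-\varphi_x/\varphi$ admissible. If $\psi\varphi\to0$ as $x\to+\infty$, then $U$ is disconjugate.
\end{lemma}

\begin{proof}
Write $L-\lambda=R(\pa_x-v_1)$ as in Lemma \ref{lemback} (i). Then $(\pa_x+v_1)R^*\varphi=0$, so $R^*\varphi=c/\psi$ for a constant $c$. Since $|R^*\varphi|\lesssim\varphi$, we get $|c|\lesssim\psi\varphi$, hence $c=0$. Therefore $R=(\pa_x-v_3)(\pa_x-v_2)$ with $v_2=-v_1-v_3$.
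\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcrit}]
\step1 Disconjugate data are global. Time reversal preserves disconjugacy, so it is enough to show $T_+=\infty$. Let $\bar v_1,\bar v_2,\bar v_3$ be the factors of \eqref{polya} at $t=0$. Apply Lemma \ref{lemforward} to $U$ and $\bar v_1$. This gives $v_1$ and a solution $U_+$ on $[0,T_+)$. By Lemma \ref{lemback} (i), $\bar v_2$ solves $(R_-)$ for $U_+(0)$. A second application of Lemma \ref{lemforward} gives $\psi_2>0$ and $v_2$.

Let $\tilde\psi$ be an eigenfunction of $U$ with $(\pa_x-v_1)\tilde\psi=\psi_2$ at $t=0$; it exists by \eqref{polya}. Both sides of this relation solve the heat equation with potential $u_+$ and grow at most exponentially, so they agree for $t\ge0$. Thus $R\psi_2=(L-\lambda)\tilde\psi=0$, and \eqref{polya} holds on $[0,T_+)$ with $v_3:=-v_1-v_2$.

Comparing the coefficients of $\pa_x$ in \eqref{polya} gives
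\be\label{miura}
u=\tfrac23(v_3-v_1)_x-\tfrac13\textstyle\sum_iv_i^2+2 .
\ee
With indices modulo $3$, the equations \eqref{burgers} for $v_1$ and $v_2$ then become
$$\pa_tv_j=\pa_x\Big(\tfrac13(v_{j+2}-v_{j+1})_x+v_j^2-\tfrac13\textstyle\sum_iv_i^2\Big),\qquad j=1,2,3 .$$
Let $d_j:=v_j-\bar v_j$. We use $\sum_jd_j=0$ and the antisymmetry of the second-order part to get
$$\frac12\frac d{dt}\sum_j\|d_j\|_{L^2}^2=\sum_j\int\Big(d_j\big(\tfrac13(\bar v_{j+2}-\bar v_{j+1})_{xx}+(\bar v_j^2)_x\big)+d_j^2\,\pa_x\bar v_j\Big)dx .$$
By Gronwall's lemma, the $d_j$ are bounded in $L^2$ on bounded time intervals. By \eqref{miura}, $u$ is bounded in $H^{-1}$ there. Since $\int|u|^3\lesssim\|u\|_{H^{-1}}^{5/4}\|u\|_{H^1}^{7/4}$, the energy then controls $\|U\|$. Hence $T_+=\infty$.

\step2 Proof of (ii). Sufficiency follows from Step 1 and Lemma \ref{lemforward}. For necessity, apply Proposition \ref{propchain} with $\eps=\frac12$. For $\lambda=0$ the roots are $0$ and $\pm\sqrt3$. Lemma \ref{lemmiddle} provides an eigenfunction $\psi$ of $U^0$ with $\psi_x/\psi\to0$ at infinity. We also have the adjoint eigenfunction $\varphi_{\sqrt3}$, and their product tends to zero at $+\infty$. By Lemma \ref{lemfactor}, $U^0(0)$ is disconjugate.

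\step3 Necessity in (i). Let $U$ be a solution on $\R$, and consider $L$ at $t=0$. By Proposition \ref{propcont} there is $\lambda_+\in[-2,2]$ with the following properties. For each $\lambda\in[\lambda_+,2]$, the equation $L^*\varphi=\lambda\varphi$ has a positive solution such that $-\varphi_x/\varphi$ is admissible and tends to $k_+(\lambda)$ at $+\infty$. If $\lambda=\lambda_+>-2$, its limit at $-\infty$ is at most $k_0(\lambda_+)$.

The time reversed solution gives $\lambda_-\in[-2,2]$ in the same way. For each $\lambda\in[-2,\lambda_-]$, the equation $L\psi=\lambda\psi$ has a positive solution such that $\psi_x/\psi$ is admissible and tends to $k_-(\lambda)$ at $+\infty$. If $\lambda=\lambda_-<2$, its limit at $-\infty$ is at least $k_0(\lambda_-)$.

Suppose that $\lambda_+>\lambda_-$. Take $\varphi$ at $\lambda_+$ and $\psi$ at $\lambda_-$. Since $k_0(\lambda_-)>k_0(\lambda_+)$, the product $\psi\varphi$ decays exponentially at both ends. Integration by parts gives $(\lambda_+-\lambda_-)\int\psi\varphi\,dx=0$, which is impossible for positive functions. So $\lambda_+\le\lambda_-$, and Lemma \ref{lemfactor} applies with any $\lambda\in[\lambda_+,\lambda_-]$.
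\end{proof}

\section{Decay in the absence of solitons}\label{secdecay}

\begin{proposition}[Decay in the cone]\label{propdecay}
Let $U$ be a solution on $[0,\infty)$ and $0<\beta<\beta_1<2$. Assume that for every $k$ with $2|k|\le\beta_1$ there is a positive eigenfunction with $\psi_x/\psi-k\in L^\infty([0,\infty);H^2)$. Then $\|U(t)\|_{[-\beta t,\beta t]}\to0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
\step1 Uniform decay. We claim that $\sup_{|x|\le\beta_1t}|u(t,x)|\to0$. Otherwise there are $t_n\to\infty$ and $x_n$ with $|u(t_n,x_n)|\ge\delta>0$ and $x_n/t_n\to-2k$, where $2|k|\le\beta_1$. We may assume $t_{n+1}/t_n\to\infty$. The piecewise linear function $\gamma$ with $\gamma(t_n)=x_n$ then satisfies $\gamma'\to-2k$.

Use \eqref{law} with $U_-=U$, $w=\psi_x/\psi-k$ and $p=u+w_x$. For $\rho(x):=\tanh(x/\ell)$, evaluated at $x-\gamma(t)$,
$$\frac d{dt}\int\rho\,\pi=-\int\rho'\Big(\tfrac12(p^2+w_x^2)+2(1-k^2)w^2+(\gamma'+2k)\pi\Big)+\frac16\int\rho'''w^2 .$$
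We have $|k|<1$, $|\pi|\lesssim p^2+w^2$ and $|\rho'''|\le4\ell^{-2}\rho'$. For large $\ell$ and large $t$, the right-hand side is thus at most $-c\int\rho'(p^2+w_x^2)\le-\frac c2\int\rho'u^2$. Since $\pi$ is bounded in $L^1$,
$$\int^\infty\!\!\int\rho'(x-\gamma(t))\,u^2\,dx\,dt<\infty .$$
This contradicts the uniform continuity of $u$.

\step2 Decay on average. Choose $\chi\in C_c^\infty(-\beta_1,\beta_1)$ equal to $1$ on $[-\beta,\beta]$. Choose a smooth nondecreasing $\rho$, with $\rho'$ supported in $[-\beta_1,\beta_1]$ and $\rho'\ge1$ on the support of $\chi$. The momentum satisfies
$$(u\omega)_t=\big(\tfrac12\omega^2+2u^2+\tfrac12u_x^2-\tfrac23u^3-\tfrac16(u^2)_{xx}\big)_x,$$
first for smooth solutions and then by approximation. Hence
$$\frac d{dt}\int\rho\Big(\frac xt\Big)u\omega=-\frac1t\int\rho'\Big(\frac xt\Big)\Big(\tfrac12\omega^2+2u^2+\frac xtu\omega+\tfrac12u_x^2-\tfrac23u^3\Big)+O(t^{-3}).$$
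The quadratic part is positive definite because $\beta_1<2$. The cubic term is absorbed for large $t$, by Step 1. Therefore $\int_1^\infty\|\chi_tU(t)\|^2\,\frac{dt}t<\infty$.

\step3 Conclusion. By Step 1, the function $g$ of Proposition \ref{prophigh} (ii) equals $\|\chi_tU(t)\|^2+o(1)$. If $g(t_n)\ge\delta>0$ along a sequence $t_n\to\infty$, that proposition gives $g\ge\delta/2$ on $[t_n,(1+\eta)t_n]$ for a fixed $\eta>0$ and large $n$. This contradicts Step 2.
\end{proof}

\section{Proof of Theorem \ref{thmres}}\label{secres}

The uniform bound is Proposition \ref{propbound}. Fix $\beta<\beta_0<\beta_1<2$. Choose $\eps$ so small that $|k_\pm(\lambda)|>1+\eps$ whenever $2|k_0(\lambda)|\le\beta_1$, and let $U^0,\dots,U^n=U$ be given by Proposition \ref{propchain}. Lemma \ref{lemmiddle} and Proposition \ref{propdecay} give
\be\label{basedecay}
\|U^0(t)\|_{[-\beta_0t,\beta_0t]}\longrightarrow0 .
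\ee
We may assume $n\ge1$. Set $\sigma:=\sum_{j=1}^n\log\psi^j$, so that
$$U=U^0+2(\sigma_{xx},\sigma_{xt}).$$
The functions $\sigma_x$, $\sigma_t$ and $\sigma_{xx}$ are bounded and uniformly continuous, by Proposition \ref{propchain} (ii) and \eqref{burgers}.

Let $\cF\subset\R^2$ be the finite set of sums of $n$ points $(k,k^2)$, with $k\in\bigcup_jZ_{\lambda_j}$. Let $\cF_1$ be the set of their first coordinates. Increasing $\beta$ slightly, we assume that both maps $(z_1,z_2)\mapsto z_2\pm\beta z_1$ are injective on $\cF$. In this section, local limits are taken along sequences $(t_\nu,x_\nu)$ with $t_\nu\to\infty$ and $|x_\nu|\le\beta t_\nu$.

\subsection{Convexity of the local limits}

\begin{lemma}[Local limits]\label{lemconvex}
Along a subsequence, $\sigma(t_\nu+\cdot,x_\nu+\cdot)-\sigma(t_\nu,x_\nu)$ converges locally uniformly, together with the derivatives $\pa_t$, $\pa_x$ and $\pa_x^2$, to $\log\tau$, where
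\be\label{tau}
\tau(t,x)=\sum_{z\in\cF}a_ze^{z_1x+z_2t},\qquad a_z\ge0 .
\ee
The corresponding local limit of $U$ is $2(\pa_x^2\log\tau,\pa_x\pa_t\log\tau)$.
\end{lemma}

\begin{proof}
\step1 A Wronskian. Pass to local limits $U^j_\infty$ of all the $U^j$, and $\Psi^j>0$ of the normalized $\psi^j$. They are defined on all of $\R^2$, and $\tau=\Psi^1\cdots\Psi^n$. By \eqref{basedecay}, $U^0_\infty=0$, so all these functions are smooth by induction. Put $A_j:=\pa_x-\Psi^j_x/\Psi^j$ and $H_j:=\pa_t-\pa_x^2-u^j_\infty$. Then $A_jH_{j-1}=H_jA_j$, and $A_j$ also intertwines the Lax operators, by Lemma \ref{lemback} (i).

The operator $A_j$ maps $\ker H_{j-1}$ onto $\ker H_j$. Indeed, if $H_jf=0$ and $A_j\tilde f=f$, then $H_{j-1}\tilde f=b(t)\Psi^j$, and we subtract $\Psi^j\int b\,dt$ from $\tilde f$. So there are solutions $f_j$ of the free heat equation with $A_{j-1}\cdots A_1f_j=\Psi^j$. Their Wronskians in $x$ are
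\be\label{wronskians}
W(f_1,\dots,f_j)=\Psi^1\cdots\Psi^j>0,\qquad 1\le j\le n .
\ee

The function $P_{\lambda_j}(\pa_x)f_j$ solves the free heat equation and is annihilated by $A_{j-1}\cdots A_1$. It is therefore a combination of $f_1,\dots,f_{j-1}$ with constant coefficients. Thus $\prod_jP_{\lambda_j}(\pa_x)$ annihilates every $f_i$. Each $f_i$ is then a combination of functions $\pa_k^le^{kx+k^2t}$ with $k\in\bigcup_jZ_{\lambda_j}$. Hence $\tau$ has the form \eqref{tau}, with coefficients $a_z$ which are polynomials in $(t,x)$.

\step2 Positivity. By \eqref{wronskians} and P\'olya's theorem \cite{Polya}, $\det(f_i(t,y_l))_{i,l}>0$ for $y_1<\dots<y_n$. Let $V(y):=\prod_{i<l}(y_l-y_i)$. Then
$$F(t,y):=\det\big(f_i(t,y_l)\big)/V(y)$$
is a nonnegative symmetric entire function of $y$, and $F_t=V^{-1}\Delta_y(VF)$.

The operator $V^{-1}\Delta_yV$ is the radial part of the Laplacian on the Hermitian $n\times n$ matrices, with the norm $(\operatorname{tr}Y^2)^{1/2}$ \cite{HC}. So $F$, evaluated on the eigenvalues of $Y$, is a nonnegative solution of the heat equation for $(t,Y)\in\R\times\R^{n^2}$. It has the form \eqref{widder}. At $Y=x\,\mathrm{Id}$ it equals a positive constant times $\tau(t,x)$. Thus $\tau$ is the Laplace transform of a nonnegative measure on $\R^2$. By Step 1 and the injectivity of the Laplace transform, this measure is supported in $\cF$. This is \eqref{tau}.
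\end{proof}

At each point, the gradient of $\log\tau$ is the mean, and its Hessian is the covariance matrix, of a probability measure supported on $\{z:a_z>0\}$. We call this set the support of $\tau$.

\subsection{The end of the proof}

\step1 A convergence principle. Let $\gamma$ be a continuous function on a half-line $[T,\infty)$. Suppose that every sequence $\gamma(t_\nu+\cdot)$ with $t_\nu\to\infty$ has a locally uniformly convergent subsequence. Suppose also that each limit is either strictly increasing, or constant with a value in a fixed finite set $S$. Then $\gamma$ converges, and so all these limits are constant.

Indeed, otherwise there are levels $\ell_1<\ell_2$ with $\ell_2\notin S$, and intervals $[t_\nu,t_\nu']$ tending to infinity, such that $\gamma(t_\nu)=\ell_2$, $\gamma(t_\nu')=\ell_1$ and $\gamma\le\ell_2$ on $[t_\nu,t_\nu']$. Their lengths are bounded below, by compactness. A limit of $\gamma(t_\nu+\cdot)$ equals $\ell_2$ at $0$, so it is strictly increasing. But it is at most $\ell_2$ just after $0$, a contradiction.

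\step2 The edges of the cone. Let $\gamma(t):=(\sigma_t\pm\beta\sigma_x)(t,\pm\beta t)$. Its limits are the functions $\frac d{ds}\log\tau(s,\pm\beta s)$. By the choice of $\beta$, such a function is strictly increasing unless $\tau$ is a single exponential. By Step 1, all local limits along the line $x=\pm\beta t$ are one and the same exponential. In particular $\sigma_x(t,\pm\beta t)$ tends to some $\alpha_\pm\in\cF_1$.

\step3 Level curves of $\sigma_x$. Let $g\notin\cF_1$. Wherever $\pa_x\log\tau=g$, we have $\pa_x^2\log\tau\ge\dist(g,\cF_1)^2>0$. By Lemma \ref{lemconvex}, for large $t$ every solution $x\in[-\beta t,\beta t]$ of $\sigma_x(t,x)=g$ satisfies $\sigma_{xx}(t,x)>0$. There is thus exactly one solution $\xi_g(t)$ if $\alpha_-<g<\alpha_+$, and none otherwise. The function $\xi_g$ is continuous, and $\beta t-|\xi_g(t)|\to\infty$ by Step 2.

Let $\tau$ be a local limit along $(t_\nu,\xi_g(t_\nu))$. For each $s$, the equation $\pa_x\log\tau(s,x)=g$ has a unique solution $\Xi(s)$. By the uniqueness of $\xi_g$, we have $\xi_g(t_\nu+s)-\xi_g(t_\nu)\to\Xi(s)$ locally uniformly. The limits of $\gamma(t):=\sigma_t(t,\xi_g(t))$ are therefore the functions $(\pa_t\log\tau)(s,\Xi(s))$. Their derivative in $s$ is
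$$\frac{\det\nabla^2\log\tau}{\pa_x^2\log\tau}\,(s,\Xi(s)).$$
If the support of $\tau$ is not contained in a line, this derivative is positive for all $s$. Otherwise the limit is constant, equal to the height above $g$ of a line through two points of $\cF$. By Step 1, the support of every local limit along $\xi_g$ lies on a line.

\step4 The solitons. If this line has slope $-c$, the local limit of $U$ is a nonzero travelling wave of speed $c$ in $X$. So it is a translate of $\bQ_c(x-ct)$. The function $\pa_x\log\tau$ is then determined by $c$, by its limit at $x=-\infty$, and by its value $g$ at the origin. This leaves finitely many possibilities. The set of limits along the continuous curve $\xi_g$ is connected, so there is only one. Hence there are $c$ and $b$ such that
$$U(t,\xi_g(t)+b+\cdot)\to\bQ_c,\qquad \xi_g(t+s)-\xi_g(t)\to cs .$$
The first convergence is in the energy norm on bounded intervals, by Proposition \ref{prophigh} (i). The second is locally uniform in $s$.

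Let $J_g$ be the range of this function $\pa_x\log\tau$. It is an open interval containing $g$, with endpoints in $\cF_1$. If $g'\in J_g\setminus\cF_1$, then $\xi_{g'}-\xi_g$ converges and $J_{g'}=J_g$. If $g'\notin J_g$, then $|\xi_{g'}-\xi_g|\to\infty$. So there are finitely many intervals $J_g$, and they are disjoint. Choose one $g$ in each, in increasing order, and set $x_j(t):=\int_t^{t+1}\xi_g(s)\,ds-\frac c2+b$ and $c_j:=c$. Then $x_j-\xi_g\to b$, $\dot x_j\to c_j$ and $x_{j+1}-x_j\to\infty$.

Consider now a local limit along points whose distance to all the $x_j$ tends to infinity. If the points stay near an edge of the cone, the limit of $U$ vanishes by Step 2. If not, $\pa_x\log\tau$ takes no value outside $\cF_1$. It is then constant, and the limit of $U$ vanishes again. With $\mathbf S(t):=\sum_j\bQ_{c_j}(\cdot-x_j(t))$, we have proved that for every $R$,
\be\label{localres}
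\sup_{|x|\le\beta t}\|U(t)-\mathbf S(t)\|_{[x-R,x+R]}\longrightarrow0 .
\ee

\step5 Convergence on the whole cone. Steps 2--4 apply to each of $U^1,\dots,U^n$, and we may choose $\beta$ generic for all of them. Let $\Omega_{t,R}$ be the interval $[-\beta t,\beta t]$, minus the $R$-neighborhoods of the centers of the solitons of all these solutions. It is a union of a bounded number of intervals.

Take a local limit along points of $\Omega_{t,R}$, with $t\to\infty$ and $R\to\infty$. All the $U^j_\infty$ vanish, so by \eqref{pair} and \eqref{defr} each $v^j$ tends to a root of $P_{\lambda_j}$. Hence
$$\lim_{R\to\infty}\ \limsup_{t\to\infty}\ \sup_{\Omega_{t,R}}\big(\dist(v^j,Z_{\lambda_j})+|v^j_x|\big)=0 .$$
We can therefore apply Lemma \ref{lemroot} on each component, with the equation $(R_-)$ for $U^{j-1}$. Together with \eqref{backlund}, it gives
$$\|U^j(t)\|_{\Omega_{t,R}}\lesssim\|U^{j-1}(t)\|_{\Omega_{t,R}}+\|v^j_x(t)\|_{H^1(\Omega_{t,R})}\lesssim\|U^{j-1}(t)\|_{\Omega_{t,R}}+o(1),$$
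where $o(1)$ tends to zero as $t\to\infty$ and then $R\to\infty$. By \eqref{basedecay} and induction, $\|U(t)\|_{\Omega_{t,R}}=o(1)$. Also $\|\mathbf S(t)\|_{\Omega_{t,R}}=o(1)$. The rest of $[-\beta t,\beta t]$ is covered by a bounded number of intervals of length $2R$, on which \eqref{localres} applies. This proves \eqref{resolution}. \qed

\end{document}
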